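\documentclass[11pt]{article}

\usepackage[a4paper,margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\eps}{\varepsilon}
\newcommand{\ext}{\operatorname{ext}}
\newcommand{\sav}{\operatorname{sav}}
\newcommand{\sm}{\setminus}

\title{A Proof of Ore's Conjecture to Second Order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ore's conjecture of 1967 predicts the least number $f_k(n)$ of edges in a $k$-critical graph on $n$ vertices. The predicted value is the sum of a term linear in $n$ and a term periodic in $n$, which can be as large as about $k^2/8$. Kostochka and Yancey proved that the linear term is a lower bound. We prove that the periodic term is also necessary, up to a factor $1-k^{-1/8}$, for all large $k$ and every $n$. The proof combines a descent through independent sets, a random partial colouring, and a potential function that depends on the order modulo $k-1$. The exact conjecture remains open.
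\end{abstract}

\section{Introduction}

A graph is \emph{$k$-critical} if it has no $(k-1)$-colouring while each of its proper subgraphs has one. For $k\ge4$ and $n\ge k+2$, let $f_k(n)$ be the least number of edges in a $k$-critical graph on $n$ vertices. The problem of determining $f_k(n)$ goes back to Dirac~\cite{Dirac57}; see~\cite[Problem~5.3]{JT}. Haj\'os' construction gives
\begin{equation}
f_k(n+k-1)\le f_k(n)+\frac{(k+1)(k-2)}2,
\label{eq:hajos}
\end{equation}
and in 1967 Ore~\cite{Ore} conjectured that equality always holds.

The values of $f_k(n)$ for $n\le2k$ are known, so the conjecture predicts an explicit formula. Let $a\in\{1,\ldots,k-1\}$ be congruent to $n-1$ modulo $k-1$, and put
\[
F_k(n)=\frac{(k+1)(k-2)n-k(k-3)}{2(k-1)},\qquad
P_k(n)=\frac{a(k-1-a)}2.
\]
The known values and \eqref{eq:hajos} give
\begin{equation}
f_k(n)\le F_k(n)+P_k(n)-\frac{k-1-a}{k-1},
\label{eq:ore}
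\end{equation}
and Ore's conjecture is equivalent to equality in \eqref{eq:ore}. The last fraction is less than one. The linear term $F_k(n)$ is a known lower bound, so what remains in question is the periodic term $P_k(n)$. We determine this term asymptotically, in every residue class and uniformly in $n$.

\begin{theorem}\label{thm:main}
There is an integer $k_0$ such that, for all $k\ge k_0$ and all $n\ge k+2$,
\[
F_k(n)+\bigl(1-k^{-1/8}\bigr)P_k(n)\le f_k(n)\le F_k(n)+P_k(n).
\]
\end{theorem}

Thus $f_k(n)$ is within $k^{15/8}/8$ of Ore's value for every $n$. We do not prove equality in \eqref{eq:ore}, and we have not optimized the exponent $1/8$. One step of the proof gives a second estimate, valid for every $k$. Its error is $O(k\log^2k)$ when $n=O(k)$. All logarithms are binary.

\begin{theorem}\label{thm:allk}
For all $k\ge4$ and $n\ge k+2$,
\[
f_k(n)\ge F_k(n)+P_k(n)-10n\log^2(2n).
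\]
\end{theorem}

\paragraph{Related work.}
Earlier results concern either small orders or the linear term. Gallai~\cite{Gallai} proved that
\[
f_k(n)=\tfrac12\bigl((k-1)n+(n-k)(2k-n)\bigr)-1\qquad(k+2\le n\le2k-1),
\]
and Kostochka and Stiebitz~\cite{KS} proved that $f_k(2k)=k^2-3$. These are the initial values behind \eqref{eq:ore}. Gallai's argument rests on the decomposition of small critical graphs into joins, which is unavailable at larger orders.

Bounds on the linear term were obtained by Gallai, by Krivelevich~\cite{Krivelevich}, and by Kostochka and Stiebitz; see~\cite[Section~1]{KY} for the history. Kostochka and Yancey~\cite{KY} then proved $f_k(n)\ge F_k(n)$. This settles Ore's conjecture for $k=4$ and for $n\equiv1\pmod{k-1}$, and leaves a gap of up to about $k^2/8$ otherwise. In~\cite{KYBrooks} they characterized the graphs attaining their bound. They thereby settled $k=5$ and three further residue classes with $k\in\{6,7\}$, and showed that $f_k(n)\ge F_k(n)+1$ when $k\ge6$ and $n\not\equiv1\pmod{k-1}$. To our knowledge, this is the best previous bound for general $n$. Theorem~\ref{thm:main} replaces the added $1$ by a quantity between $(1/2-o(1))k$ and $(1/8-o(1))k^2$, which is asymptotically best possible in each class.

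Later work has treated critical graphs without large cliques~\cite{GLP,KPdensity}, and list and correspondence colouring~\cite{Bradshaw}. Those results concern the coefficient of $n$.

\paragraph{Outline of the proof.}
Put $r=k-1$ and take a counterexample to Theorem~\ref{thm:main} of least order. Theorem~\ref{thm:allk} shows that its average degree is at most $r+r^{1/8+o(1)}$. A critical graph this sparse contains a clique of order close to $r$ with few outgoing edges. From this clique we obtain a proper induced subgraph that loses its $r$-colourability when a few edges are added. A potential argument shows that a smallest counterexample has no such subgraph.

\paragraph{The descent.}
Our starting point is the edge estimate in Sadhu's proof of Albertson's conjecture~\cite[Section~3]{Sadhu}. There one repeatedly deletes an independent triple, passes to a critical subgraph with one colour fewer, and counts the edges lost, including those at the other discarded vertices. Sadhu refers to Fox, Tidor and Zhang~\cite{FTZ} for an earlier use of such deletions.

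The relevance to Ore's problem is numerical. If $n=qr+a+1$ with $2\le a\le r$, then deleting $q+1$ independent vertices removes at least $(q+1)r$ edges. This is exactly the decrease in the right side of \eqref{eq:ore} when $(k,n)$ is replaced by $(k-1,n-q-1)$. The difficulty is that almost the whole graph may be discarded in passing to the critical subgraph, and degree counts then no longer pay for the discarded part. We therefore run the descent on graphs with lists, so that the induction hypothesis applies to that part too. We also choose the independent set at random, so that few edges are counted twice.

\paragraph{Finding a clique.}
The tools here come from work on Reed's conjecture~\cite{Reed,MR}. In particular, we follow Kelly and Postle~\cite{KPlocal,KPdensity} in combining repeated colours, colours outside a list, and a suitable colouring order; see also~\cite{HKNT}. We need control of the edges leaving the clique as well as of its order, so we give complete proofs.

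\paragraph{A periodic potential.}
The last step adapts the contraction and edge-addition argument of Kostochka and Yancey~\cite[Section~3]{KY}. Their potential is linear. We observe that the argument tolerates the periodic term, because that term is subadditive. Multiplying the term by $1-k^{-1/8}$ supplies the margin that the argument needs.

\medskip
Section~\ref{sec:prelim} collects the elementary inequalities. Section~\ref{sec:descent} carries out the descent and proves Theorem~\ref{thm:allk}. Section~\ref{sec:clique} finds and removes the clique, Section~\ref{sec:potential} treats the potential, and Section~\ref{sec:final} proves Theorem~\ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}

Graphs are finite and simple, $[r]=\{1,\ldots,r\}$, and $V$ is the vertex set of the graph under discussion. We write $m(X)$ for the number of edges inside $X$, and $e(X,Y)$ for the number between disjoint sets $X$ and $Y$. For a numerical function $x$ on vertices, $x(X)=\sum_{v\in X}x(v)$. An $(r+1)$-critical graph has minimum degree at least $r$ and is $r$-edge-connected~\cite{Dirac53}.

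\subsection{Two functions of the order}

For an integer $t\equiv a\pmod r$ with $0\le a\le r$, define
\[
g_r(t)=\frac{a(r-a)}2,\qquad \phi_r(t)=\frac{(r-1)t}2+g_r(t).
\]
With $k=r+1$ and $\rho=(r+1)/2-1/r$, we have
\begin{equation}
F_k(n)=\rho(n-1)+1,\qquad P_k(n)=g_r(n-1).
\label{eq:FP}
\end{equation}
The successive differences of $\phi_r$, starting from $\phi_r(0)=0$, run cyclically through $r-1,r-2,\ldots,0$. Hence $\phi_r$ is nondecreasing, and $0\le\phi_r(t)\le rt$ for $t\ge0$.

\begin{lemma}[Subadditivity]\label{lem:subadd}
The function $g_r$ is even, and $g_r$ and $\phi_r$ are subadditive. Moreover, for integers $r\ge2$ and $s,t\ge0$,
\begin{equation}
\phi_r(t+s)\le\phi_{r-1}(t)+\max\{t,(r-1)s\}.
\label{eq:step}
\end{equation}
\end{lemma}
\begin{proof}
Evenness is immediate. For $0\le a,b\le r$, the difference $g_r(a)+g_r(b)-g_r(a+b)$ equals $ab$ if $a+b\le r$, and $(r-a)(r-b)$ otherwise. This gives subadditivity.

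Let $n_1,\ldots,n_r$ be nonnegative integers with sum $N$, and let $c_h$ count the indices $i$ with $n_i\ge h$. Then $\sum_{h\ge1}c_h=N$ and $\sum_{i<j}|n_i-n_j|=\sum_{h\ge1}c_h(r-c_h)$. Consequently
\[
\sum_{i<j}\max\{n_i,n_j\}=\frac{(r-1)N}2+\sum_{h\ge1}g_r(c_h)\ge\phi_r(N),
\]
with equality if the $n_i$ differ by at most one. Now split $t$ into parts $n_1,\ldots,n_{r-1}$ differing by at most one, and put $n_r=s$. The pairs with $j<r$ contribute $\phi_{r-1}(t)$. The first $r-1$ parts are all at least $s$ or all at most $s$, so the other pairs contribute $\max\{t,(r-1)s\}$.
\end{proof}

\subsection{Probabilistic inequalities}

Let $I_1,\ldots,I_N$ be indicator variables revealed in successive steps of a random process, and let $p_i$ be the probability that $I_i=1$ given the earlier steps. For $z>0$, the conditional expectation of $z^{I_i}$ is $1+(z-1)p_i\le e^{(z-1)p_i}$. Induction on $N$ gives
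\begin{equation}
\mathbb E\Bigl[z^{\sum I_i}\,e^{-(z-1)\sum p_i}\Bigr]\le1.
\label{eq:martingale}
\end{equation}

We also use two standard results; see~\cite{MR}. By the Chernoff bound, a sum of independent $[0,1]$-valued variables with mean at most $\mu$ is at least $2\mu$ with probability at most $e^{-\mu/3}$. The Local Lemma concerns finitely many events, each of probability at most $p$ and each mutually independent of all but at most $d\ge1$ of the others. It states that if $4pd\le1$, then with positive probability none occurs.

\section{Descent through independent sets}\label{sec:descent}

An \emph{$r$-instance} is a graph together with lists $L(v)\subseteq[r]$, possibly empty. It is \emph{critical} if the graph has no proper colouring from these lists but every proper induced subgraph has one. Every uncolourable instance contains a nonempty critical one. Put
\[
\delta(v)=r-|L(v)|,\qquad d^*(v)=d(v)+\delta(v).
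\]
In a critical instance $d(v)\ge|L(v)|$, so $d^*(v)\ge r$. Define the \emph{weight} and the \emph{deletion cost} of a set $X$ by
\[
w(X)=m(X)+\delta(X),\qquad c(X)=w(X)+e(X,V\sm X).
\]
Thus $c(X)=w(V)-w(V\sm X)$ and $d^*(X)\le2c(X)$. We bound $w(V)$ from below by giving colour $r$ to an independent set and removing that colour from all other lists.

\subsection{Choosing the independent set}

The set should carry much weight, while no vertex should have many neighbours in it.

\begin{lemma}[A spread independent set]\label{lem:spread}
Consider a critical $r$-instance on $n$ vertices. Put $\Lambda=\log(2n)$ and $V_0=\{v:r\notin L(v)\}$. There is an independent set $S\subseteq V\sm V_0$ such that
\begin{equation}
|V_0|+d^*(S)\ge n-|S|,\qquad
|N(v)\cap S|\le\frac{4\Lambda d^*(v)}r\quad(v\in V).
\label{eq:spread}
\end{equation}
\end{lemma}
\begin{proof}
Start with $S=\emptyset$, and throughout put $y=n-|V_0|-d^*(S)-|S|$. At least $y$ vertices lie outside $V_0\cup S\cup N(S)$. While $y>0$, add one of them to $S$, chosen uniformly at random. The final set is independent and satisfies the first inequality.

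Each step lowers $y$ by more than $r$. Call a step \emph{early} if it starts with $y>r$. At most one step is not early. The $i$th smallest value of $y$ at an early step exceeds $ir$, so the sum of $1/y$ over early steps is at most $(1+\ln n)/r\le\Lambda/r$.

Fix $v$, put $\xi=\Lambda d^*(v)/r\ge\Lambda\ge1$, and let $Z$ count the neighbours of $v$ chosen in early steps. A step chooses a neighbour with conditional probability at most $d(v)/y$. Over the early steps these probabilities always sum to at most $\xi$. By \eqref{eq:martingale}, $\mathbb E2^Z\le e^\xi\le2^{2\xi}$, and hence
\[
\mathbb P(Z\ge3\xi)\le2^{-\xi}\le\frac1{2n}.
\]
Some outcome avoids all $n$ of these events. In it, $|N(v)\cap S|\le3\xi+1\le4\xi$ for every $v$.
\end{proof}

\subsection{Paying for the discarded vertices}

Put $\eps(n)=9n\log^2(2n)$ and $\eps(0)=0$. This function is superadditive. If $y,z\ge0$ are integers with $y+z\le n$ and $y\le n/2$, and $\Lambda=\log(2n)$, then
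\begin{equation}
\eps(y)+\eps(z)+9\Lambda y\le9y\bigl((\Lambda-1)^2+\Lambda\bigr)+9z\Lambda^2\le\eps(n).
\label{eq:error}
\end{equation}
So a step of the descent may lose $9\Lambda$ for each vertex of a part containing at most half the graph.

\begin{theorem}[Descent bound]\label{thm:descent}
Every critical $r$-instance on $n$ vertices satisfies $w(V)\ge\phi_r(n)-\eps(n)$.
\end{theorem}
\begin{proof}
Use induction on $r+n$, and put $\Lambda=\log(2n)$. If $r\le8\Lambda$, then $\phi_r(n)\le rn\le\eps(n)$ and there is nothing to prove. Assume $r>8\Lambda$.

\paragraph{The cost of a proper subset.}
We first show, by induction on $|U|$, that
\begin{equation}
c(U)\ge\phi_r(|U|)-\eps(|U|)\qquad\text{for every }U\subsetneq V.
\label{eq:cost}
\end{equation}
This is clear for $U=\emptyset$. Otherwise colour $V\sm U$, and remove from each list in $U$ the colours of the coloured neighbours. The resulting $r$-instance on $U$ is uncolourable, so it contains a critical instance on a nonempty set $U_1$. The weight of this instance is at most
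\[
w(U_1)+e(U_1,V\sm U)=c(U)-c(U\sm U_1).
\]
Since $|U_1|<n$, its weight is at least $\phi_r(|U_1|)-\eps(|U_1|)$. Add \eqref{eq:cost} for $U\sm U_1$. Subadditivity of $\phi_r-\eps$ then gives \eqref{eq:cost} for $U$.

\paragraph{Removing one colour.}
Take $V_0$ and $S$ from Lemma~\ref{lem:spread}. The $(r-1)$-instance on $V\sm S$ with lists $L(v)\sm\{r\}$ is uncolourable, because $S$ can receive colour $r$. It contains a critical instance on a nonempty set $J$. Put
\[
U=V\sm(J\cup S),\qquad t=|J|,\qquad s=|S|,\qquad u=|U|.
\]
In passing to the new instance, $\delta(v)$ decreases by one on $V_0$ and is unchanged elsewhere. The induction hypothesis therefore gives
\begin{equation}
w(J)\ge\phi_{r-1}(t)-\eps(t)+|J\cap V_0|.
\label{eq:J}
\end{equation}

\paragraph{A small retained part: $t\le n/2$.}
By \eqref{eq:step}, $\phi_{r-1}(t)\ge\phi_r(t)-t$. Using \eqref{eq:J}, then \eqref{eq:cost} for $V\sm J$, and finally subadditivity and \eqref{eq:error}, we obtain
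\[
w(V)=w(J)+c(V\sm J)\ge\phi_r(t)+\phi_r(n-t)-t-\eps(t)-\eps(n-t)\ge\phi_r(n)-\eps(n).
\]

\paragraph{A large retained part: $t>n/2$.}
Now $u<n/2$. Since $S$ is independent,
\begin{equation}
w(V)=\bigl(w(J)+d^*(S)\bigr)+\bigl(c(U)-e(S,U)\bigr).
\label{eq:split}
\end{equation}
We have $|J\cap V_0|\ge|V_0|-u$, because $S$ avoids $V_0$. Also $|V_0|+d^*(S)\ge\max\{t,rs\}$, by \eqref{eq:spread} and $d^*\ge r$. Thus \eqref{eq:J} and \eqref{eq:step} give
\[
w(J)+d^*(S)\ge\phi_r(t+s)-\eps(t)-u.
\]
The second inequality in \eqref{eq:spread} gives $e(S,U)\le4\Lambda d^*(U)/r\le8\Lambda c(U)/r$. By \eqref{eq:cost} and $\phi_r(u)\le ru$,
\[
c(U)-e(S,U)\ge\Bigl(1-\frac{8\Lambda}r\Bigr)c(U)\ge\phi_r(u)-\eps(u)-8\Lambda u.
\]
Substitution in \eqref{eq:split} yields $w(V)\ge\phi_r(n)-\eps(t)-\eps(u)-9\Lambda u$, and \eqref{eq:error} completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:allk}]
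With $r=k-1$ and all lists equal to $[r]$, a $k$-critical graph is a critical $r$-instance whose weight is its number of edges. By \eqref{eq:FP},
\[
F_k(n)+P_k(n)\le\phi_r(n-1)+n\le\phi_r(n)+n.
\]
Now apply Theorem~\ref{thm:descent}.
\end{proof}

\section{A clique with few outgoing edges}\label{sec:clique}

The error in Theorem~\ref{thm:allk} matters only when $P_k(n)/n$ is small, and then a counterexample has average degree close to $r$. We now study critical graphs of this kind. Throughout the section $r$ is sufficiently large, and constants in $O(\cdot)$ are absolute.

\subsection{Saving colours}

For a vertex $v$ of an $r$-instance, let $\beta(v)$ count the nonadjacent pairs $\{u,u'\}\subseteq N(v)$ with $|L(u)\cap L(u')|\ge r/10$, and put
\[
\alpha(v)=\sum_{u\in N(v)}|L(u)\sm L(v)|,\qquad
\sigma(v)=\frac{\alpha(v)+\beta(v)}r.
\]
Given a partial colouring, let $\sav(v)\ge0$ be the number of coloured neighbours of $v$ minus the number of colours of $L(v)$ that appear on them. Put $c_0=10^{-6}$.

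\begin{lemma}[Partial colouring]\label{lem:savings}
Every $r$-instance of maximum degree at most $2r$ has a proper partial colouring from its lists in which each vertex has at most $r/20$ coloured neighbours, and $\sav(v)\ge c_0\sigma(v)$ whenever $\sigma(v)\ge\log^2r$.
\end{lemma}
\begin{proof}
Independently for every vertex $u$ and colour $i\in L(u)$, mark $u$ with $i$ with probability $p=1/(100r)$. In rounds $i=1,\ldots,r$, give colour $i$ to each uncoloured vertex that is marked with $i$ and has no neighbour marked with $i$. This colouring is proper. Call a vertex \emph{active} if it has any mark. Vertices are active independently, each with probability at most $1/100$. Hence a fixed vertex $v$ has more than $r/20$ coloured neighbours with probability at most $e^{-r/150}$.

Suppose $\sigma(v)\ge\log^2r$. An \emph{opportunity} for $v$ is a pair $(I,i)$ of one of two kinds. Either $I=\{u\}\subseteq N(v)$ and $i\in L(u)\sm L(v)$, or $I=\{u,u'\}\subseteq N(v)$ is a nonadjacent pair and $i\in L(u)\cap L(u')$. Give it mass $p^{|I|}$. The total mass $\mu$ satisfies
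\[
\mu\ge p\alpha(v)+p^2\beta(v)r/10\ge10^{-5}\sigma(v).
\]
Let the \emph{load} of $u$ be the mass of the opportunities containing $u$. Each load is at most $pr+2p^2r^2\le1$, and the loads sum to at most $2\mu$. The total load of the active vertices has mean at most $\mu/50\le\mu/4$. So, except with probability $e^{-\mu/12}$, the opportunities with no active vertex have mass at least $\mu/2$.

Reveal the marks in order of colour. Call $(I,i)$ \emph{available} if no vertex of $I$ has a mark smaller than $i$. Say that round $i$ \emph{succeeds} if, for some available $(I,i)$, the vertices of $N(v)\cup N(I)$ marked with $i$ are exactly those of $I$. In that case $I$ is exactly the set of neighbours of $v$ coloured $i$. Thus $\sav(v)$ is at least the number of successful rounds.

The events belonging to different sets $I$ in one round are disjoint, and each has conditional probability at least $p^{|I|}(1-p)^{6r}\ge0.9p^{|I|}$. Every opportunity with no active vertex is available. Outside the exceptional event above, the conditional probabilities $p_i$ of success therefore satisfy $\sum p_i\ge0.4\mu$. By \eqref{eq:martingale} with $z=1/2$, the probability that $\sum p_i\ge0.4\mu$ and at most $\mu/10$ rounds succeed is at most $2^{\mu/10}e^{-\mu/5}\le e^{-\mu/10}$.

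Since $\mu/10\ge c_0\sigma(v)$, the conclusion fails at any given vertex with probability $e^{-\Omega(\log^2r)}$. Failure at $v$ is determined by the marks within distance two of $v$, so it is mutually independent of all but $(2r+1)^4$ other failures. The Local Lemma applies.
\end{proof}

\subsection{A nearly isolated set}

\begin{lemma}[Small boundary]\label{lem:isolated}
Let $G$ be $(r+1)$-critical with average degree at most $r+E$, where $\log^2r\le E\le\sqrt r$. Then there is a set $C\subseteq V$ with
\[
r/3\le|C|\le r+O(E),\qquad e(C,V\sm C)=O(Er).
\]
\end{lemma}
\begin{proof}
Put $x(v)=d(v)-r\ge0$, $b=6/c_0$ and $B=200b$. Choose $U\subseteq V$ minimizing
\[
B\bigl(x(U)-2E|U|\bigr)+e(U,V\sm U).
\]
This expression is negative for $V$ and zero for $\emptyset$, so $U\ne\emptyset$. Comparing $U$ with $U\sm C$ gives
\begin{equation}
Bx(C)+e(C,V\sm U)\le e(C,U\sm C)+2BE|C|\qquad(C\subseteq U).
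\label{eq:minimal}
\end{equation}
For $v\in U$, let $d_U(v)$ be its degree in $G[U]$, and put $\ell(v)=r-|N(v)\sm U|$. Then $d_U(v)=\ell(v)+x(v)$. For $C=\{v\}$, inequality \eqref{eq:minimal} reads $(B-1)x(v)+r\le2\ell(v)+2BE$. Since $\ell(v)\le r$, it follows that
\begin{equation}
\ell(v)\ge0.49r,\qquad x(v)\le\frac{2r}B=\frac r{100b}.
\label{eq:lx}
\end{equation}
Colour $G-U$ with $r$ colours, and give each $v\in U$ a list of exactly $\ell(v)$ colours absent from its coloured neighbours. The resulting $r$-instance on $U$ is uncolourable. The quantities $\alpha,\beta,\sigma$ will refer to it.

\paragraph{A vertex at which greedy colouring fails.}
Order $U$ so that $\ell+bx$ is nonincreasing. Take the partial colouring of Lemma~\ref{lem:savings}, and try to extend it greedily in this order. This succeeds at $v$ if $\sav(v)$ plus the number of later uncoloured neighbours exceeds $x(v)$. Let $v$ be a vertex at which it fails. As $x(v)<r/20$, this vertex has fewer than $r/10$ later neighbours. Moreover $\sigma(v)<\log^2r$ or $c_0\sigma(v)\le x(v)$, so
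\[
r\sigma(v)\le rE+rx(v)/c_0.
\]
Put $N=N(v)\cap U$ and $C=N\cup\{v\}$. At least $r/3$ vertices $u\in N$ precede $v$, and each satisfies $|L(u)\sm L(v)|\ge\ell(u)-\ell(v)\ge b(x(v)-x(u))$. Summing gives $r\sigma(v)\ge2rx(v)/c_0-bx(N)$. Together, the two bounds on $r\sigma(v)$ yield
\begin{equation}
rx(v)/c_0\le rE+bx(N),\qquad r\sigma(v)\le2rE+bx(N).
\label{eq:xv}
\end{equation}

\paragraph{Nonedges in its neighbourhood.}
Let $\nu$ count the nonadjacent pairs in $N$. Put $\alpha'=\sum_{u\in N}|L(v)\sm L(u)|$, and define
\[
Y_1=\{u\in N:|L(u)\sm L(v)|\ge r/20\},\qquad
Y_2=\{u\in N\sm Y_1:|L(v)\sm L(u)|\ge r/4\}.
\]
At most $2r|Y_1|\le40\alpha(v)$ pairs meet $Y_1$. Each $u\in Y_2$ has $\ell(v)-\ell(u)\ge r/5>bx(u)$, and so comes after $v$. Hence $|Y_2|<r/10$ and $2\binom{|Y_2|}2\le|Y_2|r/4\le\alpha'$. Every other pair can be written as $\{u,u'\}$ with $u\notin Y_1$ and $u'\notin Y_1\cup Y_2$, and then
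\[
|L(u)\cap L(u')|\ge\ell(u)-|L(u)\sm L(v)|-|L(v)\sm L(u')|\ge0.19r.
\]
If such a pair is nonadjacent, it is counted by $\beta(v)$. Therefore $2\nu\le80\alpha(v)+\alpha'+2\beta(v)$.

\paragraph{The outgoing edges.}
We have $\sum_{u\in N}(\ell(u)-\ell(v))=\alpha(v)-\alpha'$. Summing degrees over $N$ and using \eqref{eq:xv} gives
\begin{align*}
e(C,U\sm C)&=\sum_{u\in N}\bigl(d_U(u)-d_U(v)\bigr)+2\nu
\le\alpha(v)-\alpha'+x(N)+2\nu\\
&\le81r\sigma(v)+x(N)\le162rE+\frac B2x(C).
\end{align*}
Insert this in \eqref{eq:minimal}. Since $|C|\le2r$, both $x(C)$ and $e(C,V\sm U)$ are $O(Er)$, and hence so is $e(C,U\sm C)$. Finally, \eqref{eq:xv} gives $x(v)=O(E)$. The bounds on $|C|=\ell(v)+x(v)+1$ follow from \eqref{eq:lx} and $\ell(v)\le r$.
\end{proof}

\subsection{Passing to a clique}

For $v\in X$, write $\ext_X(v)=|N(v)\sm X|$. We use the familiar device of giving one colour to both members of a nonadjacent pair; compare~\cite{Reed}.

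\begin{proposition}[A nearly isolated clique]\label{prop:clique}
Under the hypotheses of Lemma~\ref{lem:isolated}, there are a positive integer $D=O(E)$ and a clique $K$ such that
\begin{equation}
|K|>r-D,\qquad e(K,V\sm K)\le Dr/4,\qquad \ext_K(v)\le r/50\quad(v\in K).
\label{eq:clique}
\end{equation}
\end{proposition}
\begin{proof}
From the set $C$ of Lemma~\ref{lem:isolated}, delete the $O(E)$ vertices with $\ext_C(v)>r/200$. The remaining set $C'$ has at least $r/4$ vertices and $O(Er)$ outgoing edges, and $\ext_{C'}(v)\le r/100$ on it. Some vertex of $C'$ has $\ext_{C'}(v)=O(E)$, so minimum degree gives $|C'|\ge r-O(E)$. Fix a positive integer $T=O(E)$ with $r-T\le|C'|\le r+T$ and $e(C',V\sm C')\le Tr$. For $v\in C'$,
\begin{equation}
(d(v)-r)+|C'\sm N(v)|=|C'|-r+\ext_{C'}(v)\le T+\ext_{C'}(v)\le r/50.
\label{eq:near}
\end{equation}
The first term on the left is nonnegative, and the second is positive because it counts $v$.

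Suppose that $C'$ contains $22T$ disjoint nonadjacent pairs. Colour $G-C'$ with $r$ colours, and then give each pair a common colour, using different colours for different pairs. At most $r/50+22T<r$ colours are forbidden at each step. Call an uncoloured vertex \emph{good} if $\ext_{C'}(v)\le10T$ and it is adjacent to both members of at least $11T$ pairs. At most $r/10$ vertices fail the first condition. By \eqref{eq:near}, each pair is completely joined to all but $r/25$ vertices of $C'$, so at most $2r/25$ vertices fail the second. Hence at least $r/2$ vertices are good.

Colour the other uncoloured vertices first. By \eqref{eq:near}, each such vertex $v$ has more than $d(v)-r$ good neighbours, so a colour is available. Then colour the good vertices. Each sees at most $d(v)-11T<r$ colours, again by \eqref{eq:near}. This colours $G$, a contradiction.

Thus a maximal family of disjoint nonadjacent pairs covers fewer than $44T$ vertices. Deleting them leaves a clique $K$ with $|K|\ge r-45T$ and at most $89Tr$ outgoing edges, and with $\ext_K(v)\le r/100+44T\le r/50$. Take $D=400T$.
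\end{proof}

\subsection{Replacing the clique by edges}

Either the clique lies in an almost complete graph on $r+1$ vertices, or a few new edges force every colouring of the rest to extend to it.

\begin{lemma}[Clique replacement]\label{lem:replace}
Let $K$ be a clique with $|K|\le r$ in an $(r+1)$-critical graph $G$. Suppose that \eqref{eq:clique} holds, and let $M$ be an integer with $D\le M\le r/4$. Then one of the following holds.
\begin{enumerate}
\item[(i)] Some set of $r+1$ vertices contains at most $2DM$ nonadjacent pairs.
\item[(ii)] Adding at most $D^4r/M$ suitable edges to $G-K$ produces a graph with no $r$-colouring.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $t=r-|K|$, so that $1\le t+1\le D$. Let $Z$ consist of the vertices outside $K$ with fewer than $M$ non-neighbours in $K$. If $|Z|\ge t+1$, then $K$ and $t+1$ vertices of $Z$ contain at most $DM+D^2$ nonadjacent pairs, giving (i). Assume $|Z|\le t$.

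At most $r/4$ vertices of $K$ have $\ext_K(v)>D$. Choose a set $Q$ of $D$ other vertices of $K$, and put $Y=N(Q)\sm(K\cup Z)$. Then $|Y|\le D^2$. Each $z\in Y$ has at least $M$ non-neighbours in $K$; let $Q_z$ consist of $D$ of them with the smallest values of $\ext_K$. By averaging, $|N(Q_z)\sm K|\le D^2r/M$. This set does not contain $z$. Join $z$ to all its vertices, for every $z\in Y$. At most $D^4r/M$ edges are added to $G-K$.

Suppose the resulting graph has an $r$-colouring. For $v\in K$, let $L(v)$ be the set of colours absent from $N(v)\sm K$. The colouring does not extend to $G$, so Hall's theorem gives a nonempty $X\subseteq K$ with $|\bigcup_{v\in X}L(v)|<|X|$. In particular $|X|>r-\ext_K(v)$ for every $v\in X$. This first gives $|X|>49r/50$, so $X$ contains a vertex with $\ext_K(v)\le D$. It then gives $|X|>r-D$, so $X$ meets every $D$-element subset of $K$.

At least $r-|X|+1\ge t+1$ colours lie in no list of $X$. One of them, say $i$, is not used on $Z$. Every vertex of $X$ has a neighbour coloured $i$. Since $X$ meets $Q$, some $z\in Y$ has colour $i$. Since $X$ meets $Q_z$, so does some vertex of $N(Q_z)\sm K$. These two vertices were joined, a contradiction. Thus (ii) holds.
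\end{proof}

\section{Subsets of a smallest counterexample}\label{sec:potential}

Fix $r\ge3$ and $0<\lambda<1$. With $\rho$ as in \eqref{eq:FP}, put
\[
h(t)=\rho t+(1-\lambda)g_r(t),\qquad \Gamma=\frac{\lambda(r-1)}2.
\]
The function $h$ is subadditive. The \emph{potential} of a nonempty vertex set $R$ is
\[
\pi(R)=h(|R|-1)+1-m(R).
\]
In this section, a \emph{counterexample} is an $(r+1)$-critical graph with $\pi(V)>0$.

\subsection{Contracting colour classes}

For $1\le j\le r$, direct expansion gives
\begin{equation}
\rho(j-1)+1-\binom j2=g_r(j-1)+1-\frac{j-1}r\ge g_r(j-1).
\label{eq:Kj}
\end{equation}
If $j\ge2$, then $g_r(j-1)\ge(r-1)/2$. Hence $\pi(R)\ge\Gamma$ whenever $2\le|R|\le r$. Put $\gamma_1=1$ and $\gamma_j=\Gamma$ for $2\le j\le r$. Lemma~\ref{lem:subadd} gives $g_r(t+j-1)\ge g_r(t)-g_r(j-1)$, so \eqref{eq:Kj} also yields
\begin{equation}
h(t+j-1)+1-\binom j2\ge h(t)+\gamma_j\qquad(1\le j\le r).
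\label{eq:gain}
\end{equation}

Let $G$ be a counterexample of least order. Let $R\subsetneq V$ have more than $r$ vertices, and fix an $r$-colouring of $G[R]$. Replace $R$ by a clique $\{x_1,\ldots,x_r\}$, joining $x_i$ to the vertices outside $R$ that have a neighbour of colour $i$. An $r$-colouring of the new graph would give one of $G$. So the new graph contains an $(r+1)$-critical subgraph $W$, which has fewer vertices than $G$.

Let $W$ contain $j$ of the vertices $x_i$, and let $U$ be the set of its other vertices. We have $j\ge1$, because $G-R$ is $r$-colourable. By minimality and \eqref{eq:gain}, at least $h(|U|)+\gamma_j$ edges of $W$ meet $U$. They come from distinct edges of $G[R\cup U]$ meeting $U$. Let $y$ count the edges of $G$ from $U$ to those colour classes of $R$ whose vertex $x_i$ is not in $W$. These edges have not been counted, so $m(R\cup U)\ge m(R)+h(|U|)+\gamma_j+y$. Subadditivity gives
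\begin{equation}
\pi(R\cup U)\le\pi(R)-\gamma_j-y.
\label{eq:extension}
\end{equation}

\subsection{Adding edges}

\begin{proposition}[Potential gap]\label{prop:gap}
Let $G$ be a counterexample of least order, and let $R\subsetneq V$ with $|R|\ge2$. Then $\pi(R)\ge\Gamma$, and $G[R]$ remains $r$-colourable when fewer than $\Gamma$ edges are added to it.
\end{proposition}
\begin{proof}
We begin with an observation. Suppose that adding at most $s$ edges to a proper induced subgraph of $G$ destroys $r$-colourability. The new graph has an $(r+1)$-critical subgraph, on a set $R'$ say, and this is not a counterexample. Hence $\pi(R')\le s$ in $G$. In particular, the first assertion of the proposition implies the second.

Choose $R$ of least potential among proper subsets with at least two vertices, and suppose $\pi(R)<\Gamma$. Then $|R|>r$. Put $s=\max\{0,\lceil\pi(R)\rceil-1\}$, so that $\pi(R)\le s+1$ and $2s\le r$. The graph $G[R]$ stays $r$-colourable when at most $s$ edges are added. For $s=0$ this is criticality. For $s>0$ it follows from the observation, since $s<\pi(R)$.

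Apply the contraction above to any $r$-colouring of $G[R]$. By \eqref{eq:extension} and the choice of $R$, we have $R\cup U=V$. Thus
\[
0<\pi(V)\le\pi(R)-\gamma_j-y,
\]
which forces $j=1$ and $y<s$. Let $x_i$ be the one new vertex in $W$. Then all but fewer than $s$ of the edges leaving $R$ start at a vertex of colour $i$. We now choose the colouring so as to reach a contradiction. By edge-connectivity, at least $r\ge2s$ edges leave $R$.

\paragraph{One vertex carries almost all outgoing edges.}
Suppose that all but fewer than $s$ of these edges start at one vertex $z\in R$. Join $z$ to the other starting vertices, and colour the resulting graph on $R$. More than $s$ outgoing edges start at $z$, so $z$ has colour $i$, and no other starting vertex does. Hence $W$ is isomorphic to a subgraph of $G[U\cup\{z\}]$. This is a proper subgraph of $G$, contradicting criticality.

\paragraph{The outgoing edges are spread out.}
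Otherwise we can choose $2s$ outgoing edges with at most $s$ starting at any one vertex. List them so that edges with the same starting vertex are consecutive, and pair the $l$th with the $(s+l)$th for $1\le l\le s$. The two edges of each pair start at different vertices of $R$. Join these vertices, and colour the resulting graph on $R$. Each pair now contains an edge whose starting vertex does not have colour $i$. So $y\ge s$, a contradiction.
\end{proof}

\section{Proof of the main theorem}\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The upper bound follows from \eqref{eq:ore}. For the lower bound, put $r=k-1$ and $\lambda=k^{-1/8}$. By \eqref{eq:FP}, we must show that for large $r$ there is no counterexample in the sense of Section~\ref{sec:potential}. Suppose that $G$ is one of least order, with $n$ vertices and $m$ edges. Thus
\[
m<F_k(n)+(1-\lambda)P_k(n).
\]
Since $h(r)+1=\binom{r+1}2$, the graph $G$ is not $K_{r+1}$. Hence its cliques have at most $r$ vertices. No $k$-critical graph has $k+1$ vertices, so $n\ge k+2$.

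Theorem~\ref{thm:allk} gives $\lambda P_k(n)<10n\log^2(2n)$. If $n\le r^2$, it follows that $P_k(n)/n=O(r^{1/8}\log^2r)$. If $n>r^2$, then $P_k(n)/n\le1/8$ directly. In both cases
\[
\frac{2m}n\le r+1+\frac{2P_k(n)}n\le r+E,\qquad E:=r^{1/8}\log^3r.
\]
Proposition~\ref{prop:clique} supplies a clique satisfying \eqref{eq:clique} with $D=O(E)$. Apply Lemma~\ref{lem:replace} with $M=\lceil r^{2/3}\rceil$. In either outcome, a proper induced subgraph of $G$ loses its $r$-colourability after the addition of at most
\[
\max\{2DM,\ D^4r/M\}=O\bigl(r^{5/6}\log^{12}r\bigr)
\]
edges. But $\Gamma=(1/2-o(1))r^{7/8}$, so for large $r$ this contradicts Proposition~\ref{prop:gap}.
\end{proof}

\end{document}
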